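\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\dfn}[1]{\emph{#1}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Vol}{Vol}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}
\title[Positive Einstein $5$-manifolds with torsion]{Positive Einstein $5$-manifolds with torsion and arbitrary second Betti number}
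\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct Einstein metrics of positive scalar curvature by surgery along the fibres of Seifert bundles over K\"ahler-Einstein orbifolds. We deduce that every non-zero group which occurs as the torsion of $H_2$ for a simply-connected Einstein-Sasaki $5$-manifold also occurs, with every positive second Betti number, for a simply-connected positive Einstein $5$-manifold. When the group is $(\Z/m)^2$, we obtain all the spin$^c$ manifolds with that homology. Infinitely many of the resulting manifolds are spin and admit no Einstein-Sasaki metric.
\end{abstract}
\maketitle

\section*{Introduction}
A closed simply-connected $5$-manifold is determined by its second homology group and its second Stiefel-Whitney class \cite{Smale,Barden}. This makes five a natural dimension in which to ask which manifolds carry a \dfn{positive} Einstein metric, meaning one with positive scalar curvature. The main source of examples is Einstein-Sasaki geometry. It provides the metrics $Y^{p,q}$ on $S^2\times S^3$ \cite{GMSW}, which are studied as cohomogeneity one metrics in \cite{Conti}, and many metrics on Seifert bundles over K\"ahler-Einstein orbifolds \cite{BoyerGalicki,Kollar}.

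This source has sharp limits. A simply-connected Einstein-Sasaki $5$-manifold is spin, and Koll\'ar \cite{Kollar} proved that the non-zero groups which occur as the torsion of its second homology are
\begin{equation}
\label{eqn:List}
(\Z/m)^2,\quad (\Z/2)^{2n},\quad (\Z/3)^4,\quad (\Z/3)^6,\quad (\Z/3)^8,\quad (\Z/4)^4,\quad (\Z/5)^4,
\end{equation}
where $m,n\geq2$. He also proved that the torsion restricts the rank: one has $b_2\leq8$ for $(\Z/m)^2$ with $m\geq12$, and $b_2=0$ for $(\Z/5)^4$. Positive Einstein metrics which are not Sasakian exist on $S^5$ and $S^2\times S^3$ \cite{Bohm}, on the non-trivial $S^3$-bundle over $S^2$ \cite{HSY,CLPP} and on the Wu manifold $\mathrm{SU}(3)/\mathrm{SO}(3)$. We know of no earlier example on a simply-connected spin $5$-manifold that admits no Einstein-Sasaki metric, or on a non-spin one with torsion other than the Wu manifold.

In this paper we show that the bounds on the rank do not hold for positive Einstein metrics. Let $T$ be a group in \eqref{eqn:List} and let $k\geq1$. There are exactly two closed simply-connected spin$^c$ $5$-manifolds with $H_2=\Z^k\oplus T$, one spin and one not. We prove that \emph{at least one of them carries infinitely many positive Einstein metrics. The spin one does, except possibly for $T=(\Z/3)^4$, and both do if $T=(\Z/m)^2$} (Theorem~\ref{thm:Main}). Thus, with that one possible exception, the connected sum of a simply-connected Einstein-Sasaki $5$-manifold with torsion and any number of copies of $S^2\times S^3$ is Einstein. For $k=0$ and $T=(\Z/m)^2$, Einstein-Sasaki metrics exist unless $30$ divides $m$ \cite{Kollar}. So the rational homology spheres with $30\mid m$ are the only simply-connected spin$^c$ $5$-manifolds with this torsion for which the question remains open. We do not obtain torsion groups outside \eqref{eqn:List}.

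Our method starts from a Seifert bundle over a K\"ahler-Einstein orbifold, whose Euler class is a large multiple of the first Chern class plus a fixed class. Such a bundle is nearly Einstein and has short fibres. We replace neighbourhoods of $\ell$ fibres with small copies of the Riemannian Schwarzschild metric on $\R^2\times S^3$. The Einstein equation can then be solved up to a finite-dimensional obstruction, which is a vector field on a space of configurations of $\ell$ points. Near the boundary of this space the obstruction is the Newtonian force between the points, and the Poincar\'e-Hopf theorem provides a zero. The location of the zero is never computed, which is why $\ell$ can be arbitrary.

The same surgery was used for positive Ricci curvature by Sha and Yang \cite{ShaYang}. Gluing black hole metrics is the basis of Anderson's Dehn filling \cite{Anderson} in negative curvature, and of \cite{Hintz} in Lorentzian signature; balancing conditions are familiar from the work of Kapouleas \cite{Kapouleas}. In dimension four, positive Einstein metrics with arbitrarily large $b_2$ have recently been constructed using two-torus symmetry \cite{LiSun,Ozuch,ChuStern}. In our construction the only continuous symmetry is a circle.

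\section{Invariant deformations of Einstein-Sasaki metrics}
\label{sec:Sasaki}
In this section we show that the metrics we start from have no invariant infinitesimal deformations. We write $\Delta$ and $\Delta_L$ for the Hodge and Lichnerowicz Laplacians, with the sign of $\nabla^*\nabla$. We write $\delta$ for minus the divergence, $\delta^*$ for its adjoint, and $\beta=\delta+\frac12 d\tr$. The linearization of the Ricci tensor is
\[\Ric'=\tfrac12\Delta_L-\delta^*\beta\;,\]
and on an Einstein manifold $\Delta_L$ commutes with $\tr$, $\delta$ and $\delta^*$ \cite{Besse}.

Let $(B,h,J)$ be a compact K\"ahler-Einstein orbifold of complex dimension two, with $\Ric(h)=6h$, K\"ahler form $\omega=h(J\cdot,\cdot)$ and tangent sheaf $\Theta$. Let $G$ be a finite group of holomorphic isometries. We call $(B,G)$ \dfn{rigid} if
\[H^0(B,\Theta)=0\;,\qquad H^1(B,\Theta)^G=0\;.\]
By the Bochner formula, $b_1(B)=0$ and every closed self-dual $2$-form is a constant multiple of $\omega$. The non-zero eigenvalues of $\Delta$ on functions are at least $12$, and equality produces a holomorphic vector field.

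A circle-invariant metric on a circle orbibundle over $B$ has the form $V^2\eta^2+h'$, where $\eta$ is a constant multiple of a connection form. Set $F=d\eta$, $(F\circ F)_{ab}=F_{ac}F_b{}^c$ and $\abs{F}^2=\tr(F\circ F)$. The Einstein equation with constant $4$ reads
\begin{equation}
\label{eqn:KK}
\begin{gathered}
\frac{\Delta V}{V}+\frac14V^2\abs{F}^2=4\;,\qquad d(V^3*F)=0\;,\\
\Ric(h')-\frac{\nabla dV}{V}-\frac12V^2F\circ F=4h'\;.
\end{gathered}
\end{equation}
The solution $V=1$, $F=2\omega$, $h'=h$ is the Einstein-Sasaki metric on the circle bundle $\Sigma$ of $K_B^{-1}$. A circle-invariant symmetric $2$-tensor on $\Sigma$ is the same as a variation $(v,\alpha,b)$ of $(V,\eta,h')$, consisting of a function, a $1$-form and a symmetric tensor on $B$. We call it \dfn{invariant} if $v$, $\alpha$ and $b$ are $G$-invariant.

\begin{proposition}
\label{prop:Sasaki}
If $(B,G)$ is rigid, every invariant symmetric tensor $k$ on $\Sigma$ with $\Delta_Lk=8k$ is zero.
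\end{proposition}
\begin{proof}
The functions $\tr k$ and $\delta\delta k$ descend to $B$ and have eigenvalue $8$, so they vanish. Then $\delta k$ is coclosed with eigenvalue $8$, hence Killing, and $\norm{\delta k}^2=\langle k,\delta^*\delta k\rangle=0$. Thus $k$ solves the linearization of \eqref{eqn:KK} and is orthogonal to all Lie derivatives of the metric. It suffices to show that $k$ is itself a Lie derivative. From now on we only use the linearization of \eqref{eqn:KK}, so we are free to subtract Lie derivatives from $k$.

Denote the anti-Hermitian part of a tensor on $B$ by a subscript $A$. Projecting orthogonally to the image of the overdetermined elliptic operator $Z\mapsto(\Lie_Zh)_A$, we can assume $\delta b_A=0$. Set $f=d\alpha$, and define a Hermitian tensor $\hat f$ by $\hat f(J\cdot,\cdot)=f^{1,1}$. The last of \eqref{eqn:KK} gives
\begin{equation}
\label{eqn:LinearRicci}
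\tfrac12\Delta_Lb-\delta^*Y=4vh+2\hat f+4b-2b(J\cdot,J\cdot)\;,\qquad Y=\beta b+dv\;.
\end{equation}
Its anti-Hermitian part is $\frac12(\Delta_L-12)b_A=(\delta^*Y)_A$, and the right-hand side is orthogonal to $b_A$. By Koiso's formula (\cite{Koiso}, \cite[Chapter~12]{Besse}), $\Delta_L-12$ acts on anti-Hermitian tensors as a positive multiple of the Dolbeault Laplacian on $\Theta$-valued $(0,1)$-forms. So $b_A$ is a $G$-invariant harmonic form, and $b_A=0$ by rigidity. Then $(\delta^*Y)_A=0$, so $Y$ is holomorphic and $Y=0$.

Now write
\[\sigma=b(J\cdot,\cdot)=u\omega+\sigma^-\;,\qquad f^{1,1}=s\omega+f^-\;,\]
where the superscripts $\pm$ denote self-dual and anti-self-dual parts. A Hermitian tensor is annihilated by $\beta$ exactly when its $2$-form is closed. Since $Y=\beta(b+vh)$, the form $\sigma+v\omega$ is closed. On Hermitian tensors $\Delta_L$ corresponds to $\Delta$, so \eqref{eqn:LinearRicci} and the first of \eqref{eqn:KK} give
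\begin{equation}
\label{eqn:LinearScalar}
\Delta\sigma=4\sigma+4f^{1,1}+8v\omega\;,\qquad \Delta v+8v+4s-8u=0\;.
\end{equation}
The form $\omega+t\sigma$ is self-dual for $h+tb$, so the variation of the Hodge star takes $\omega$ to $2\sigma^-$. Hence the second of \eqref{eqn:KK} says that $6v\omega+*f+4\sigma^-$ is closed. Adding $f$ and subtracting $4(\sigma+v\omega)$, we find that $f^++(v-2u)\omega$ is closed. Therefore
\[f^+=s\omega\;,\qquad s+v-2u=c\]
for a constant $c$. The second of \eqref{eqn:LinearScalar} becomes $\Delta v+4v+4c=0$, whence $v=-c$ and $s=2u+2c$. The trace of the first is then $\Delta u=12u$, so $u=0$. Since $f$ is exact, $s=2c$ has mean zero. So $v=s=0$, and $f$ vanishes, being exact and anti-self-dual. Finally $\sigma=\sigma^-$ is closed, hence harmonic, and $\Delta\sigma=4\sigma$ gives $\sigma=0$. We are left with a closed form $\alpha$. It is exact, so $k$ is the Lie derivative along a vertical vector field.
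\end{proof}

\section{The Schwarzschild metric}
\label{sec:Schwarzschild}
We now describe the model for the surgery. Let $\tau\in\R/2\pi\Z$, $y\in\R^4$ and $r=\abs{y}=\frac12e^s$ with $s\geq0$. The Ricci-flat metric
\[g_X=\tanh^2\!s\;d\tau^2+\cosh^2\!s\,(ds^2+g_{S^3})=\Bigl(\frac{4r^2-1}{4r^2+1}\Bigr)^2d\tau^2+\Bigl(1+\frac1{4r^2}\Bigr)^2\abs{dy}^2\]
is smooth on $X=\R^2\times S^3$, where $(s,\tau)$ are polar coordinates on $\R^2$. At infinity
\begin{equation}
\label{eqn:Tail}
g_X=d\tau^2+\abs{dy}^2+r^{-2}Q+O(r^{-4})\;,\qquad Q=-d\tau^2+\tfrac12\abs{dy}^2\;.
\end{equation}
Here and below, $O(r^{-a})$ includes the corresponding bounds on derivatives. For the flat metric, $r^{-2}Q$ is harmonic and annihilated by $\beta$.

On functions of $y$, the Laplace equation is $\partial_i\bigl((1-\frac1{16}r^{-4})\partial_i\xi\bigr)=0$. Separating variables, we obtain for each $e\in\R^4$ a harmonic function $\xi_e=e\cdot y+O(r^{-2})$ on $X$. Its Hessian $\kappa_e$ is trace-free and satisfies $\Delta_L\kappa_e=0$. The Christoffel symbols of \eqref{eqn:Tail} give $\kappa_e=\kappa_e^0+O(r^{-4})$, where
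\begin{equation}
\label{eqn:Kappa}
(\kappa^0_e)_{ab}=\tfrac12\left(Q_{ab}\,\partial_e-Q_{be}\,\partial_a-Q_{ae}\,\partial_b\right)r^{-2}\;.
\end{equation}

The next lemma is a form of the perturbative uniqueness of static black holes (compare \cite{IshibashiKodama}). Our proof linearizes Israel's argument \cite{Israel}, using the conformal gauge of \cite{AgostinianiMazzieri}.

\begin{lemma}
\label{lemma:Kernel}
Let $k$ be a circle-invariant symmetric tensor on $X$ with $\Delta_Lk=0$ and $k=O(r^{-1/4})$. Then $k=\kappa_e$ for some $e\in\R^4$.
\end{lemma}
\begin{proof}
The flat Laplacian of each component of $k$ is $O(r^{-17/4})$. Hence $k=O(r^{-2})$, and iterating we get $k=r^{-2}A+O(r^{-3})$ with $A$ constant. Both $\tr k$ and $\delta k$ are harmonic and decay, so they vanish by the maximum principle. These two conditions force $A=0$. Thus $k=O(r^{-3})$ and $\Ric'(k)=0$. We treat separately the parts of $k$ which are odd and even under $\tau\mapsto-\tau$. Write $g_X=V^2d\tau^2+h_X$, with $V=\tanh s$.

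The odd part corresponds to a variation $\alpha$ of $d\tau$, where $\alpha$ is a $1$-form on $[0,\infty)\times S^3$ which is smooth up to the boundary. With respect to $h_X$, the equations $\Ric'(k)=0$ and $\delta k=0$ become $\delta(V^3d\alpha)=0$ and $\delta(V^3\alpha)=0$. Integration by parts in the first shows that $\alpha$ is closed, hence exact. Integration by parts in the second then gives $\alpha=0$.

The even part is a variation of $(V,h_X)$. Substitute $V=\tanh\varphi$ and $h_X=\cosh^2\!\varphi\;\tilde h$. In terms of $\tilde h$, the equations for a Ricci-flat metric of this form are
\begin{equation}
\label{eqn:Static}
\Delta\varphi=0\;,\qquad \Ric=2\coth(2\varphi)\nabla d\varphi-2\,d\varphi^2+2\abs{d\varphi}^2\tilde h\;,
\end{equation}
and the Bochner formula yields
\begin{equation}
\label{eqn:Bochner}
\Delta\abs{d\varphi}^2+2\coth(2\varphi)\langle d\abs{d\varphi}^2,d\varphi\rangle=-2\abs{\nabla d\varphi}^2\;.
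\end{equation}
For $g_X$ we have $\varphi=s$ and $\tilde h=ds^2+g_{S^3}$. The variations $\dot\varphi$ of $\varphi$ and $\gamma$ of $\tilde h$ are $O(e^{-s})$ on this cylinder, and they are respectively odd and even under $s\mapsto-s$.

The variation $q=2\partial_s\dot\varphi-\gamma_{ss}$ of $\abs{d\varphi}^2$ tends to zero at infinity. It vanishes at $s=0$, because $k$ is smooth on $X$. Linearizing \eqref{eqn:Bochner} gives $\Delta q+2\coth(2s)\partial_sq=0$, so $q=0$. Let $Z=\dot\varphi\,\partial_s+W$, where $W$ is the decaying vector field tangent to $S^3$ such that $\partial_sW_a=\gamma_{sa}-\partial_a\dot\varphi$. Then $W$ is even in $s$, and $Z$ is smooth and bounded on $X$. After subtracting the Lie derivative along $Z$, we have $\dot\varphi=0$, and $\gamma=\gamma(s)$ is a decaying family of tensors on $S^3$.

The first of \eqref{eqn:Static} now gives $\partial_s\tr\gamma=0$, and the mixed part of the second gives $\partial_s\delta\gamma=0$. So $\gamma(s)$ is trace-free and divergence-free, and the tangential part reads
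\[\gamma''+2\coth(2s)\gamma'=(\Delta_L-4)\gamma=(\nabla^*\nabla+2)\gamma\;,\]
with the operators of $S^3$. Hence $N(s)=\norm{\gamma(s)}^2_{L^2}$ satisfies $(N'\sinh2s)'\geq0$. Since $N'\sinh 2s$ vanishes at $s=0$, the function $N$ is non-decreasing. It tends to zero, so $\gamma=0$.

We have shown that $k=\Lie_Zg_X$, and $\beta k=0$ gives $\nabla^*\nabla Z=0$. The components of $Z$ are bounded and have flat Laplacian $O(r^{-4})$, so $Z$ tends to some $e\in\R^4$. By the maximum principle $Z=\nabla\xi_e$, and $k=\kappa_{2e}$.
\end{proof}

\section{Surgery along the fibres}
\label{sec:Surgery}
In this section and the next, $(B,G)$ is rigid and $L$ is a line orbibundle whose isomorphism class is $G$-invariant. Let $P_p$ be the circle bundle of $K_B^{-p}\otimes L$. We only consider integers $p>0$ for which $P_p$ is a manifold. Choose a connection form $\theta$ of period $2\pi$ with harmonic curvature $d\theta=6p\,\omega+\zeta$, so that $\zeta$ is independent of $p$. Since $b_1(B)=0$, each element of $G$ lifts to a bundle automorphism preserving $\theta$. These lifts form an extension of $G$ by the circle, and \dfn{invariant} will mean invariant under this extension. Set
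\[\eps=\frac1{3p}\;,\qquad D=\eps^{-1/4}\;,\qquad\lambda=\eps D\;.\]
Since $\eps\,d\theta=2\omega+\eps\zeta$, the metric $g^0=\eps^2\theta^2+h$ satisfies $\Ric(g^0)=4g^0+O(\eps)$.

The $G$-invariant subsets of $\ell$ elements in the regular part of $B$ form a manifold; fix a connected component $\X$. A tangent vector at $x=\{x_1,\dots,x_\ell\}\in\X$ is a $G$-invariant element $a=(a_i)$ of $\bigoplus T_{x_i}B$. Choose $r_0>0$ so that every ball of radius $r_0$ in $B$ lies in one of finitely many geodesically convex uniformizing charts. The \dfn{neighbours} of $x_i$ are the preimages of $x$ in such a chart which lie within $r_0$ of a fixed lift of $x_i$, other than that lift. Let $\sep(x)$ be the least distance from a point of $x$ to one of its neighbours, or $r_0$ if there are none. Thus $\sep(x)$ is small when two points are close, and also when a point is close to the singular locus.

Suppose $\sep(x)\geq10\lambda$. Around each $x_i$ take normal coordinates $y$, and trivialize $P_p$ by radial parallel transport. Then
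\[g^0=\eps^2d\tau^2+\abs{dy}^2+O(\abs y)\;.\]
Remove the sets $\abs y<\eps/2$ and collapse the fibres over $\abs y=\eps/2$. The result is a manifold $M_x$, obtained from $P_p$ by $\ell$ surgeries. The map $(\tau,y)\mapsto(\tau,y/\eps)$ identifies the region $\abs{y}\leq2\lambda$ with a subset of $X$. Fix a cutoff function $\varrho$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and set
\[g_x=\varrho(\abs y/\lambda)\,\eps^2g_X+\bigl(1-\varrho(\abs y/\lambda)\bigr)g^0\]
near each $x_i$, and $g_x=g^0$ elsewhere. This metric is invariant.

Let $\rho$ be the distance from $x$ in $B$, regarded as a function on $M_x$ (if $\ell=0$, take $\rho=1$). Define the weight $w=(\lambda/\rho)^{1/4}$, and note that $w\leq CD^{1/4}$. All constants are independent of $p$ and $x$. The curvature of $g_x$ and its derivatives are bounded at scale $\rho$. So we can define scale-invariant H\"older norms $\abs{\,\cdot\,}_{j,\alpha}$ at each point, by pulling back to a ball of radius $c\rho$ in the tangent space; Schauder estimates then hold uniformly. On invariant tensors we use the norms
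\[\norm k=\sup w^{-1}\abs k_{2,\alpha}\;,\qquad\norm f'=\sup\rho^2w^{-1}\abs f_{0,\alpha}\;.\]

We consider the Einstein operator in the Bianchi gauge,
\[\Phi(k)=\Ric(g_x+k)-4(g_x+k)+\delta^*_{g_x+k}\beta_{g_x}k=\Phi(0)+\mathcal Dk+N(k)\;,\]
whose linear part is $\mathcal D=\frac12\Delta_L-4$. The quantity $\rho^2\abs{\Phi(0)}_{0,\alpha}$ is $O(\lambda^2)$ for $\rho\leq\lambda$, it is $O(D^{-2}+\lambda)$ for $\lambda\leq\rho\leq2\lambda$, and it is $O(\eps)$ elsewhere. Therefore
\begin{equation}
\label{eqn:Errors}
\norm{\Phi(0)}'\leq CD^{-2}\;,\qquad\norm{N(k)-N(k')}'\leq CD^{1/4}(\norm k+\norm{k'})\norm{k-k'}\;,
\end{equation}
where the second inequality holds when $D^{1/4}(\norm k+\norm{k'})$ is small.

Fix a compactly supported function $\varrho_0=\varrho_0(s)\geq0$ on $X$ such that $\int_X\varrho_0\langle\kappa_e,\kappa_{e'}\rangle=c_0\,e\cdot e'$ with $c_0>0$. For $a\in\bigoplus T_{x_i}B$, let $\psi_a$ be the tensor on $M_x$ that equals $\varrho_0\kappa_{a_i}$ on the $i$-th copy of $X$ and zero elsewhere. It is trace-free, and $\norm{\psi_a}'$ is comparable to $D^{-1/4}\abs a$. Let $\mathcal H_x$ be the space of invariant $C^{2,\alpha}$ tensors that are $L^2$-orthogonal to every $\psi_a$. By averaging, it suffices to impose orthogonality for $a\in T_x\X$.

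\begin{lemma}
\label{lemma:Linear}
For large $p$, the map $(k,a)\mapsto\mathcal Dk-\psi_a$ is an isomorphism from $\mathcal H_x\oplus T_x\X$ to the space of invariant $C^{0,\alpha}$ tensors, and
\[\norm k+D^{-1/4}\abs a\leq C\norm{\mathcal Dk-\psi_a}'\;.\]
\end{lemma}
\begin{proof}
The operator $\mathcal D$ is elliptic and self-adjoint, so the map has index zero and we only need the estimate. If it fails, there is a sequence with $p\to\infty$ along which the left-hand side equals one and the right-hand side tends to zero. We pass to subsequences without comment.

On the $i$-th copy of $X$, the pair $D^{-1/4}(\eps^{-2}k,a_i)$ converges to $(k_\infty,e)$, where $k_\infty=O(r^{-1/4})$ and $\frac12\Delta_Lk_\infty=\varrho_0\kappa_e$. Pair with $\kappa_e$ and integrate by parts. The boundary term at radius $r$ is $O(r^{-5/4})$, so $e=0$. Lemma~\ref{lemma:Kernel} and the orthogonality condition then give $k_\infty=0$.

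Consequently $\norm k\to1$ and $\norm{\mathcal Dk}'\to0$. By the Schauder estimates there are points $q$ with $\abs{k(q)}\geq c\,w(q)$, and by the previous paragraph $\rho(q)/\eps\to\infty$. Consider the tensors $k/w(q)$.

If $\rho(q)\to0$, rescale a uniformizing chart by $1/\rho(q)$. The components of the limit are harmonic functions, not all zero, on the complement of a finite non-empty set $Z\subset\R^4$. They are bounded by a multiple of $\dist(\cdot,Z)^{-1/4}$. So they extend across $Z$ and tend to zero at infinity, which is absurd.

Otherwise, regard $k/w(q)$ as a triple of tensors on $B$, using the form $\eps\theta$ in place of $\eta$. Since $\eps\,d\theta\to2\omega$, the limit is a non-zero invariant solution of $\Delta_Lk=8k$ on $\Sigma$, defined away from finitely many fibres. It grows at most like the distance from them to the power $-1/4$. In codimension four such a singularity is removable, and this contradicts Proposition~\ref{prop:Sasaki}.
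\end{proof}

\begin{proposition}
\label{prop:Reduction}
For large $p$ and every $x\in\X$ with $\sep(x)\geq10\lambda$, the equation
\[\Phi(k)=\psi_a\;,\qquad(k,a)\in\mathcal H_x\oplus T_x\X\]
has a solution with $\norm k\leq CD^{-2}$, which depends continuously on $x$. If $a=0$, then $g=g_x+k$ is a smooth metric with $\Ric(g)=4g$.
\end{proposition}
\begin{proof}
By \eqref{eqn:Errors} and Lemma~\ref{lemma:Linear}, the contraction principle gives a unique solution with $\norm k\leq CD^{-2}$. Nearby manifolds $M_x$ can be identified equivariantly so that $g_x$ and $\psi_a$ vary smoothly, and continuity follows. The solution is smooth by elliptic regularity.

If $a=0$, then $\Ric(g)+\delta_g^*W=4g$ with $W=\beta_{g_x}k$, so $g$ is a compact Ricci soliton. By Perelman's theorem \cite{Perelman}, $W-df$ is Killing for some function $f$. As $\Ric(g)+\nabla df=4g$ determines $f$ up to a constant, $f$ is invariant and is annihilated by all Killing fields. In particular $\abs{df}^2=\langle W,df\rangle$. After adding a constant to $f$, the standard identity for gradient solitons becomes
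\[\Delta_gf+\langle W,df\rangle-8f=0\;.\]
The tensor $fg_x$ lies in $\mathcal H_x$, because the $\psi_a$ are trace-free, and $\mathcal D(fg_x)=\frac12(\Delta_{g_x}f-8f)g_x$. Comparing the two operators, we obtain
\[\norm{\mathcal D(fg_x)}'\leq CD^{1/4}\norm k\norm{fg_x}\;.\]
For large $p$, Lemma~\ref{lemma:Linear} forces $f=0$.
\end{proof}

\section{Balancing}
\label{sec:Balancing}
We now look for zeroes of the vector field $a=a(x)$ defined by Proposition~\ref{prop:Reduction}. Fix a smooth function $\Psi\geq0$ on $(0,\infty)$ that equals $t^{-2}$ for small $t$ and vanishes for $t\geq r_0/2$. Define
\[E(x)=\frac12\sum_i\sum_{x'}\Psi\bigl(\dist(x_i,x')\bigr)\;,\]
where $x'$ runs over the neighbours of $x_i$ and distances are measured in the chart. The $i$-th component of $\nabla E$ is the gradient of $\sum_{x'}\Psi(\dist(\cdot,x'))$ at $x_i$. By $G$-invariance, $\nabla E$ is tangent to $\X$. When $\sep(x)$ is small we have
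\[\sep(x)^{-2}\leq E(x)\leq C\sep(x)^{-2}\;,\]
so $E$ is proper.

\begin{lemma}
\label{lemma:Repulsion}
If $\sep(x)$ is small enough, then $\abs{\nabla E}\geq c\sep(x)^{-3}$.
\end{lemma}
\begin{proof}
Otherwise, take a sequence of counterexamples and rescale a chart by $1/\sep(x)$ around a point that realizes $\sep(x)$. The preimages of $x$ which stay at bounded distance converge to at least two distinct points $y_j\in\R^4$, and
\[\sum_{j\neq i}\frac{y_i-y_j}{\abs{y_i-y_j}^4}=0\quad\text{for all }i\;.\]
If $\abs{y_i}$ is maximal, every term has positive inner product with $y_i$, a contradiction.
\end{proof}

\begin{lemma}
\label{lemma:Force}
There is a constant $c_1>0$ such that $D^3a-c_1\lambda^3\nabla E\to0$ as $p\to\infty$, uniformly on $\{\sep(x)\geq10\lambda\}$.
\end{lemma}
\begin{proof}
It suffices to consider a sequence of configurations, with a point $x_i$ chosen in each, and prove the claim for the $i$-th component along a subsequence. Rescale the coordinates $(\eps\tau,y)$ around $x_i$ by $1/\lambda$, keeping the names $(\tau,y)$. The preimages of $x$ at bounded distance converge to points $y_0=0,y_1,\dots,y_N$ at mutual distance at least $10$, and
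\[\lambda^3(\nabla E)_i\to\nabla U(0)\;,\qquad U(y)=\sum_{j\geq1}\abs{y-y_j}^{-2}\;.\]
Since $\lambda=o(D^{-2})$, the rescaled metric $g_x$ differs from the flat one by $D^{-2}(u+o(1))$ on compact sets that avoid the $y_j$, where
\[u=\sum_{j\geq0}\varrho(\abs{y-y_j})\abs{y-y_j}^{-2}Q\;.\]
On the same sets the rescaled tensors $D^2k$ converge to a tensor $k_\infty$. It is bounded by a multiple of $\dist(\cdot,\{y_j\})^{-1/4}$, and it satisfies the flat equation
\[\Ric'(u)+\tfrac12\nabla^*\nabla k_\infty=0\;.\]

We draw three consequences. First, $\Ric'(u)=0$ for $0<\abs y<1$, so $k_\infty$ is smooth and harmonic on the unit ball. Second, the Bianchi identity shows that $\beta k_\infty$ is harmonic. It is $O(\dist(\cdot,\{y_j\})^{-5/4})$, so its singularities are removable and it vanishes. Third, the $\tau\tau$ component of $\Ric'(u)$ is $\frac12\nabla^*\nabla u_{\tau\tau}$, so $(u+k_\infty)_{\tau\tau}$ is harmonic. Its singularities and its decay identify it with $-\sum_{j\geq0}\abs{y-y_j}^{-2}$. Therefore
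\begin{equation}
\label{eqn:Limit}
\beta k_\infty=0\;,\qquad(k_\infty)_{\tau\tau}=-U\quad\text{on }\{\abs y<1\}\;.
\end{equation}

Now work on the $i$-th copy of $X$, with the metric $g_X$. On $\{r\leq D/2\}$ the tensor $\hat k=\eps^{-2}k$ is $O(D^{-7/4}r^{-1/4})$, and it satisfies
\[\tfrac12\Delta_L\hat k+O(D^{-7/2}r^{-5/2})+O(\eps^2)=\varrho_0\kappa_{a_i}\;.\]
Pair this equation with $\kappa_e=O(r^{-3})$ and integrate over $\{r\leq D/2\}$. The two error terms contribute $O(D^{-7/2})$ and $O(\eps^2D)$, which are $o(D^{-3})$. By Green's formula and rescaling,
\[c_0D^3\,a_i\cdot e\to\pi\int_{\abs y=1/2}\langle k_\infty,\partial_r\kappa^0_e\rangle-\langle\partial_rk_\infty,\kappa_e^0\rangle\;.\]
For a harmonic function $f$ on the ball, the analogous integral for the pair $f$, $\partial_br^{-2}$ equals $4\pi^2\partial_bf(0)$. By \eqref{eqn:Kappa}, the limit is therefore
\[2\pi^3\bigl(\partial_e\langle k_\infty,Q\rangle+(\delta k_\infty)(e)\bigr)=2\pi^3\bigl((\beta k_\infty)(e)-\tfrac32\partial_e(k_\infty)_{\tau\tau}\bigr)\;,\]
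evaluated at the origin. By \eqref{eqn:Limit}, this is $3\pi^3\partial_eU(0)$.
\end{proof}

Lemma~\ref{lemma:Repulsion} shows that $\X$ retracts onto a compact sublevel set of $E$, so its Euler characteristic is defined. We can now prove the gluing theorem.

\begin{theorem}
\label{thm:Gluing}
Let $(B,G)$ be rigid, let $L$ be a line orbibundle with $G$-invariant isomorphism class, and let $\X$ be a component of the space of $G$-invariant configurations with $\chi(\X)\neq0$. Then for every sufficiently large $p$ such that $P_p$ is a manifold, there is some $x\in\X$ for which $M_x$ carries an invariant metric with $\Ric(g)=4g$. The volumes of these metrics tend to zero as $p\to\infty$.
\end{theorem}
\begin{proof}
Let $K=\{x\in\X\mid E(x)\leq(10\lambda)^{-2}\}$. For large $p$, Lemma~\ref{lemma:Repulsion} implies that $K$ is a compact manifold with boundary and a deformation retract of $\X$. On $K$ we have $\sep(x)\geq10\lambda$, so the continuous vector field $a$ is defined. On $\partial K$ we have $\sep(x)\leq C\lambda$, so $\lambda^3\abs{\nabla E}$ is bounded away from zero. By Lemma~\ref{lemma:Force}, $a$ points outwards along $\partial K$. Since $\chi(K)\neq0$, the Poincar\'e-Hopf theorem gives a zero of $a$, and Proposition~\ref{prop:Reduction} gives the metric. Its volume is $2\pi\eps(\Vol(B)+o(1))$.
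\end{proof}

\section{Rigid orbifolds}
\label{sec:Orbifolds}
In this section we produce the orbifolds to which Theorem~\ref{thm:Gluing} will be applied. Each has the form $B=(S,(1-\frac1m)C)$, where $S$ is a toric surface and $C$ is a curve of positive genus defined by a polynomial $f$. We distinguish two cases.

\smallskip
(\emph{i}) Let $m\geq2$ and $f=x^3+y^3+z^3$. Let $S$ be the blow-up of $\PP^2$ at $(1:-1:0)$, with exceptional curve $E_0$, and let $C$ be the proper transform of the cubic. Then $C$ is a smooth anticanonical curve. The group $G\cong\Z/6$ is generated by $\sigma\colon z\mapsto e^{2\pi i/3}z$ and by the involution $\iota$ that exchanges $x$ and $y$.

\smallskip
(\emph{ii}) Let $S=\PP(1,1,n)$, and let $f$ be one of the quasi-smooth polynomials
\[f_1=z^2x+y^{2n+1}+x^{2n+1}\;,\qquad f_2=z^2+xy^{2n-1}+x^{2n}\;.\]
Their degrees $d$ are $2n+1$ and $2n$, and the genus $g(C)$ is $n$ and $n-1$ respectively. The group $G$ is generated by the map $\sigma$ which multiplies $y$ by a primitive root of unity, of order $2n+1$ or $2n-1$ respectively. We take the following values, where $I=m(n+2)-(m-1)d$ and $T=(\Z/m)^{2g(C)}$:
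\[
\begin{array}{c|cccc|cc}
f&f_1&f_1&f_1&f_1&f_2&f_2\\\hline
(n,m)&(n,2),\ n\geq2&(2,3)&(2,4)&(3,3)&(3,5)&(5,3)\\
I&3&2&1&1&1&1\\
T&(\Z/2)^{2n}&(\Z/3)^4&(\Z/4)^4&(\Z/3)^6&(\Z/5)^4&(\Z/3)^8
\end{array}
\]
In every column $m$ and $d$ are coprime. So $B$ is the quotient of the link of $w^m=f(x,y,z)$ by the circle action with weights $(m,m,mn,d)$. If $\OO_B(1)$ is the orbibundle associated with this link, then $K_B^{-1}=\OO_B(I)$.

\smallskip
Pairs of these types are not new: see \cite{CheltsovMartinez} for (\emph{i}), and \cite{Kollar,ParkWon} for (\emph{ii}). We need these particular symmetric members, so we verify the required properties directly.

\begin{lemma}
\label{lemma:Rigid}
In both cases $H^0(B,\Theta)=0$ and $H^1(B,\Theta)^G=0$. For every $\ell\geq0$ there is a component $\X$ of $G$-invariant configurations of $\ell$ points with $\chi(\X)=\pm1$.
\end{lemma}
\begin{proof}
Regard $S$ as an orbifold. The direct image of $\Theta$ is $T_S(-\log C)$, and $H^1(S,T_S)=0$. So we have an exact sequence
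\[0\to H^0(B,\Theta)\to H^0(S,T_S)\to H^0(C,\OO_C(C))\to H^1(B,\Theta)\to0\;.\]
The middle map sends a derivation $Z$ of weight zero, taken modulo the Euler field, to $Zf$ modulo $f$. The partial derivatives of $f$ form a regular sequence, and their Koszul relations have positive weight. So this map is injective.

We now compare the $\sigma$-invariant parts. In case (\emph{i}), the invariant cubics through $(1:-1:0)$ are spanned by $z^3$ and three binary cubics, so the target has dimension three. The invariant vector fields include the matrices acting on $(x,y)$ that preserve the line through $(1,-1)$, which form a space of dimension three. In case (\emph{ii}) there are four invariant monomials of degree $d$, so the target again has dimension three. The fields $y\partial_y$, $z\partial_z$ and $x^n\partial_z$ are invariant and independent. In both cases the middle map is onto the invariant part, as required.

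The space of unordered $j$-tuples of distinct points in a thrice-punctured sphere has Euler characteristic $\binom{-1}{j}=(-1)^j$. In case (\emph{ii}), $G$ fixes the rational curve $\{y=0\}$ pointwise. This curve meets the singular locus of $B$ at the vertex and at two further points of $C$. We let $\X$ consist of the $\ell$-tuples in the complement of these three points.

In case (\emph{i}), $\sigma$ fixes the proper transform $Y$ of $\{z=0\}$ pointwise. The involution $\iota$ exchanges the two points of $Y\cap C$ and fixes two other points of $Y$. Removing these four points and dividing by $\iota$, we obtain a thrice-punctured sphere. If $\ell=2j$, we let $\X$ consist of the unions of $j$ of the corresponding orbits. If $\ell=2j+1$, we add the isolated fixed point $(0:0:1)$.
\end{proof}

\begin{lemma}
\label{lemma:KE}
In both cases $B$ has a $G$-invariant K\"ahler-Einstein metric with positive scalar curvature.
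\end{lemma}
\begin{proof}
Set $\Delta_S=(1-\frac1m)C$. The divisor $-(K_S+\Delta_S)$ is ample: it is $-\frac1mK_S$ in case (\emph{i}) and $\OO_S(I/m)$ in case (\emph{ii}). We shall prove that its stability threshold, the infimum of the local thresholds $\delta_q$ over $q\in S$, is greater than one. Then the pair is uniformly K-stable \cite{BlumJonsson}, so it has a K\"ahler-Einstein metric \cite{LiTianWang}. This is a smooth orbifold metric \cite{BBEGZ,LiTian}. Since $H^0(B,\Theta)=0$ it is unique \cite{BBEGZ}, and therefore $G$-invariant.

We use the estimate of Abban and Zhuang \cite[Theorem~3.2]{AbbanZhuang}. Let $R$ be a curve through $q$, or an exceptional curve over $q$, of plt type. Then
\[\delta_q\geq\min\Bigl\{\frac{A(R)}{\mathsf S(R)},\ \inf_{q'}\frac{A_R(q')}{\mathsf S(R;q')}\Bigr\}\;.\]
Here $q'$ runs over the points of $R$ above $q$. The numerators are the log discrepancies with respect to $\Delta_S$ and to the different on $R$. The denominators are the coordinates of the barycentre of the Okounkov body of the flag $(R,q')$.

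Choose a two-torus in $\mathrm{Aut}(S)$ that fixes $q$, with toric orbifold coordinates $z_1,z_2$ at $q$. Let $s_i$ be the mean, over the moment polygon of $-(K_S+\Delta_S)$, of the order of vanishing along $\{z_i=0\}$. Let $W$ be the length of the range of this order for $i=1$. If $q\notin C$, the choice $R=\{z_2=0\}$ gives $\delta_q\geq\min\{1/s_1,1/s_2\}$.

If $q\in C$, we shall arrange that $C=\{z_2=cz_1^e+\cdots\}$ with $c\neq0$, and take for $R$ the exceptional curve of the blow-up with weights $(1,e)$. Then
\[\frac{A(R)}{\mathsf S(R)}=\frac{1+e/m}{s_1+es_2}\;.\]
The two toric points of $R$ give the ratios $1/s_1$ and $1/s_2$. At any other point $A_R(q')\geq1/m$, and $\mathsf S(R;q')$ is half the weighted mean of the lattice lengths of the slices of the polygon determined by $R$. These lengths are at most $W/e$, and they tend to zero at the vertex corresponding to $q$. So $\mathsf S(R;q')<W/(2e)$. Thus $\delta_q>1$ whenever
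\begin{equation}
\label{eqn:Criterion}
s_1,s_2<1\;,\qquad s_1+es_2<1+\frac em\;,\qquad W\leq\frac{2e}m\;.
\end{equation}

In case (\emph{i}), let $\{z_2=0\}$ be the fibre of the ruling through $q$. Let $\{z_1=0\}$ be $E_0$ if $q\in E_0$, and otherwise a line through $q$, disjoint from $E_0$ and transverse to $C$ at $q$. Since $C\cdot E_0=1$ and $C$ is a bisection, $C$ has the required form with $e\leq2$. The polygon of $-K_S$ is $\{0\leq i\leq2,\ 0\leq j\leq i+1\}$, where $i$ and $j$ are the orders along $E_0$ and along the fibre. Its barycentre is $(\frac76,\frac{13}{12})$, and the order along a line is $2-i$. Hence
\[s_1\leq\frac7{6m}\;,\qquad s_2=\frac{13}{12m}\;,\qquad W=\frac2m\;,\]
and \eqref{eqn:Criterion} holds.

In case (\emph{ii}), set $t=I/m\leq3/m$. If $q$ is not the vertex, let $\{z_2=0\}$ be the ruling through $q$, and let $\{z_1=0\}$ be a curve of degree $n$ through $q$ which misses the vertex and is transverse to $C$ at $q$. Then $s_1=t/(3n)$, $s_2=t/3$ and $W=t/n$. At the vertex take $(z_1,z_2)=(y,x)$, so that $s_1=s_2=t/3$ and $W=t$. The vertex lies on $C$ only for $f_1$, and then $e=2n+1$. In each case \eqref{eqn:Criterion} holds.

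Only finitely many lower bounds occur in this argument, so $\inf\delta_q>1$.
\end{proof}

\section{The Einstein $5$-manifolds}
It remains to identify the manifolds $M_x$. We use two known results. By Barden's classification \cite{Barden}, for $k\geq1$ and $T$ in \eqref{eqn:List} there are exactly two closed simply-connected spin$^c$ $5$-manifolds with $H_2=\Z^k\oplus T$, and exactly one of them is spin. By \cite{Kollar}, a smooth Seifert bundle $P$ over $(S,(1-\frac1m)C)$ with $H_1(P;\Z)=0$ has
\begin{equation}
\label{eqn:Homology}
H_2(P;\Z)\cong\Z^{b_2(S)-1}\oplus(\Z/m)^{2g(C)}\;.
\end{equation}

\begin{theorem}
\label{thm:Main}
Let $T$ be one of the groups \eqref{eqn:List} and let $k\geq1$. Consider the two closed simply-connected spin$^c$ $5$-manifolds with $H_2\cong\Z^k\oplus T$. At least one of them carries a sequence of metrics with $\Ric(g)=4g$ whose volumes tend to zero. Moreover:
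\begin{itemize}
\item if $T\neq(\Z/3)^4$, the spin manifold carries such a sequence;
\item if $T=(\Z/m)^2$, both manifolds do.
\end{itemize}
\end{theorem}
\begin{proof}
By Lemmas~\ref{lemma:Rigid} and~\ref{lemma:KE}, Theorem~\ref{thm:Gluing} applies to the orbifolds of Section~\ref{sec:Orbifolds}, for every $\ell\geq0$.

We first compute $w_2(M_x)$. Let $\phi$ be a function on $B$ which is negative on the removed balls, positive outside their closures, and has $0$ as a regular value. Then $M_x$ is the hypersurface $\abs v^2=\phi$ in the total space of $K_B^{-p}\otimes L$. It lies in the smooth part of this complex orbifold, and it is two-sided. Hence $w_2(M_x)$ is the reduction of the pullback of the integral class
\begin{equation}
\label{eqn:W2}
(p+1)c_1(B)+c_1(L)\;.
\end{equation}
In particular, $M_x$ is always spin$^c$.

\smallskip
Suppose $T=(\Z/m)^2$, and let $B$ be as in case (\emph{i}). Let $H$ be the class of a line. Then $C=3H-E_0$ and $H$ form a basis of $H^2(S;\Z)$. The integral orbifold cohomology $H^2(B;\Z)$ is the group of line orbibundles, and it is freely generated by $H$ and $A=C/m=c_1(B)$. Take $c_1(L)=qH$ with $q\in\{1,2\}$, and take $p$ coprime to $2m$. The local groups along $C$ then act faithfully on the fibres, so $P_p$ is a manifold.

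The fundamental group of the complement of a smooth plane cubic is generated by a meridian. In $S\setminus C$ this meridian bounds a disc contained in $E_0$. So $B$ is simply connected as an orbifold, and $\pi_1(P_p)$ is cyclic. By the Gysin sequence, $b_1(P_p)=0$ and
\[H^2(P_p;\Z)=(\Z A\oplus\Z H)/\Z(pA+qH)\cong\Z\;.\]
Therefore $P_p$ is simply connected, and $H_2(P_p;\Z)=\Z\oplus T$ by \eqref{eqn:Homology}.

Surgery on a circle in a simply-connected $5$-manifold amounts to a connected sum with an $S^3$-bundle over $S^2$. So for $\ell=k-1$ the manifold $M_x$ is simply connected, with $H_2=\Z^k\oplus T$. If $q=2$, the class \eqref{eqn:W2} is even and $M_x$ is spin. If $q=1$, the pullback of \eqref{eqn:W2} to $P_p$ equals that of $A$, which generates $H^2(P_p;\Z)$. Then $P_p$ is not spin, and neither is $M_x$. In each case the diffeomorphism type is independent of $p$ and $x$, and we let $p\to\infty$.

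\smallskip
For the other groups, let $B$ be as in the corresponding column of case (\emph{ii}). The link $P$ of $w^m=f$ is simply connected, being the link of an isolated hypersurface singularity of dimension three. By \eqref{eqn:Homology}, $H_2(P;\Z)=T$. Take $L=\OO_B(1)$ and $p$ divisible by $2mn$, and set $N=pI+1$. The orders of the isotropy groups of $P$ divide $mn$, so $\Z/N$ acts freely and $P_p=P/(\Z/N)$. Thus $\pi_1(P_p)=\Z/N$ is generated by a principal fibre. Since $N$ is coprime to $m$ and $\Z/N$ acts trivially on homology, the spectral sequence of the covering gives $H_2(P_p;\Z)=T$.

Take $\ell=k$. Removing $k$ circles does not change $\pi_1$ or $H_2$, and attaching the copies of $D^2\times S^3$ kills the fibre. So $M_x$ is simply connected, and we have an exact sequence
\[0\to T\to H_2(M_x;\Z)\to\Z^k\to\Z/N\;.\]
Hence $H_2(M_x;\Z)\cong\Z^k\oplus T$. One of the two possible manifolds occurs for infinitely many $p$. Finally, the class \eqref{eqn:W2} is $(I+N)\,c_1(\OO_B(1))$ with $N$ odd. So $M_x$ is spin whenever $I$ is odd, which covers every column except that of $(\Z/3)^4$.
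\end{proof}

\begin{remark}
For a fixed Einstein constant, the volume is locally constant on the moduli space of Einstein metrics \cite[Chapter~12]{Besse}. So each manifold obtained in Theorem~\ref{thm:Main} has a moduli space with infinitely many components. The non-spin ones admit no Einstein-Sasaki metric. By Koll\'ar's bounds, neither do the spin ones with $T=(\Z/m)^2$, $m\geq12$ and $k\geq9$, nor those with $T=(\Z/5)^4$.
\end{remark}

\end{document}
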